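\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\Alt}{\mathbb{A}}
\newcommand{\fie}{\Bbbk}
\newcommand{\NA}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\ot}{\otimes}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
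\newtheorem{question}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\title[Nichols algebras: odd dimension and finiteness]{Finite-dimensional Nichols algebras of simple Yetter--Drinfeld modules over groups: odd dimension and a finiteness theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In characteristic zero, consider the absolutely irreducible Yetter--Drinfeld modules over non-abelian groups that have generating support and a finite-dimensional Nichols algebra. We classify those of odd dimension. We also prove that, in all dimensions together, they give only finitely many braided vector spaces. It follows that all but finitely many non-abelian finite simple groups collapse.
\end{abstract}

\maketitle

\section{Introduction}

The first step of the lifting method for pointed Hopf algebras \cite{AS} is to decide when a Yetter--Drinfeld module $V$ over a group $G$ has a finite-dimensional Nichols algebra $\NA(V)$. One may assume that $G$ is generated by the support $\supp V=\{x\in G:V_x\ne0\}$. In characteristic zero the answer is known for abelian groups \cite{H}. For non-abelian groups, \cite{HV1,HV2} reduce the problem to irreducible $V$. There the Weyl groupoid carries no information, and examples are scarce.

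\begin{exa}\label{exa:five}
Let $(p,\alpha)$ be one of $(3,2)$, $(5,2)$, $(5,3)$, $(7,3)$, $(7,5)$. The rack $\Aff(p,\alpha)$ is $\Z/p\Z$ with $i\triangleright j=(1-\alpha)i+\alpha j$. Suppose that $G$ is generated by distinct elements $g_i$, $i\in\Z/p\Z$, with $g_ig_jg_i^{-1}=g_{i\triangleright j}$, and that $V$ has a basis $(v_i)$ with $\deg v_i=g_i$ and $g_iv_j=-v_{i\triangleright j}$. Then $\dim\NA(V)<\infty$; see \cite{AG,GHV}.
\end{exa}

Heckenberger, Meir and Vendramin \cite{HMV} proved that these are the only absolutely irreducible examples of prime dimension. Andruskiewitsch, Heckenberger and Vendramin \cite{AHV} extended this to all solvable groups; their list is summarized in Table~\ref{tab:solvable}. Over non-solvable groups two braidings with finite-dimensional Nichols algebra are known, both supported on the ten transpositions of $\Sym_5$.

\begin{table}[ht]
\caption{The examples over solvable groups in characteristic zero.}
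\label{tab:solvable}
\begin{tabular}{|c|c|c|c|}
\hline
$\dim V$ & $X=\supp V$ & $\Inn X$ & $\dim\NA(V)$\\
\hline
3 & $\Aff(3,2)$ & $\Sym_3$ & $12$\\
4 & $(123)^{\Alt_4}$ & $\Alt_4$ & $72$, $5184$\\
5 & $\Aff(5,2)$, $\Aff(5,3)$ & $C_5\rtimes C_4$ & $1280$\\
6 & $(12)^{\Sym_4}$, $(1234)^{\Sym_4}$ & $\Sym_4$ & $576$\\
7 & $\Aff(7,3)$, $\Aff(7,5)$ & $C_7\rtimes C_6$ & $326592$\\
\hline
\end{tabular}
\end{table}

Many non-solvable supports have been excluded. Andruskiewitsch, Angiono, Heckenberger, Lentner, Reiher and Vendramin \cite{FK} recently settled the transpositions of $\Sym_n$ for $n\ge6$. For groups of Lie type see Andruskiewitsch and Carnovale \cite{AC} and the references there. Infinite families remained open, such as the irreducible classes of $\PSL_r(q)$ with $r$ prime. We prove two results that make no assumption on the structure of the group.

\begin{thm}\label{thm:odd}
Let $\fie$ have characteristic zero, and let $V$ be an absolutely irreducible Yetter--Drinfeld module over a group generated by $\supp V$. Suppose that $\dim V$ is odd and greater than one. Then $\dim\NA(V)<\infty$ if and only if $V$ is as in Example~\ref{exa:five}.
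\end{thm}

Dimension two does not occur under these hypotheses, so this contains the main theorem of \cite{HMV}. The second result covers all dimensions.

\begin{thm}\label{thm:finite}
Let $\fie$ be algebraically closed of characteristic zero. Up to isomorphism, only finitely many braided vector spaces $V$ with $\dim V>1$ and $\dim\NA(V)<\infty$ come from an irreducible Yetter--Drinfeld module over a group generated by its support.
\end{thm}

A finite group \emph{collapses} if every non-zero Yetter--Drinfeld module over it has an infinite-dimensional Nichols algebra. Equivalently, its group algebra is the only finite-dimensional pointed Hopf algebra with this group of group-likes \cite{AFGV}. It is conjectured that all non-abelian finite simple groups collapse. According to \cite{AC}, this is open for $\PSL_2(q)$ with $q\equiv3\bmod4$, for the Steinberg groups, and for three sporadic groups.

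\begin{cor}\label{cor:collapse}
All but finitely many finite almost simple groups collapse.
\end{cor}

Both theorems depend on the classification of finite simple groups. We do not compute the bound implicit in Theorem~\ref{thm:finite}, and we do not prove that the known list is complete in even dimension.

Section~\ref{ss:prelim} collects the classification results that we use. Section~\ref{ss:almost} reduces the problem to almost simple groups and treats classes of involutions. Sections~\ref{ss:orders} and~\ref{ss:positive} develop criteria for infinite dimension, which Section~\ref{ss:minimal} applies to the minimal cases. The theorems are proved in Sections~\ref{ss:odd} and~\ref{ss:finite}, and Section~\ref{ss:example} contains an example.

\subsection*{The strategy of the proof}
By \cite{HV1,HV2,AHV}, the subracks of $\supp V$ are severely restricted. This is the principle behind the criteria of type C and $\Omega$ in \cite{ACG,AC}. Together with \cite{FK} and group theory, it gives Theorem~\ref{thm:odd}, and it reduces Theorem~\ref{thm:finite} to a few families with almost no subracks.

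For these families we reduce an order of $V$, as in \cite{HMV}, modulo every prime. Over a non-solvable group hardly any new relation may appear. In degree two this comparison goes back to \cite{AHV}, and it gives us control of the cocycle. In degree three we show that it forces a Seifert manifold to have torsion-free homology, and the Euler number then bounds the size of Hurwitz orbits. For the general link between Nichols algebras and the topology of configuration spaces see \cite{KS}. Finally, we apply the partial semisimplification of \cite{FK}. We find primitive elements like those used there for $\Sym_6$, but in such numbers that they yield a Dynkin diagram with a vertex of too large valency.

\section{Preliminaries}\label{ss:prelim}

Let $V$ be absolutely irreducible over $G=\langle\supp V\rangle$ with $\dim\NA(V)<\infty$. We may extend scalars, so from now on $\fie$ is algebraically closed of characteristic zero. Each $x\in\supp V$ acts on $V_x$ by the same root of unity $\lambda$. The derived subgroup $G'$ is finite and $G=G'\langle x\rangle$; see \cite[\S2]{HMV}. For a suitable $n\geq1$, the subgroup $\langle x^n\rangle$ is central, acts trivially on $V$, and meets $G'$ trivially. Dividing by it does not change the braiding. Hence we may assume that $G$ is finite.

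Our racks are subsets $Y$ of finite groups closed under $y\triangleright z=yzy^{-1}$. The \emph{orbits} of $Y$ are those of $\Inn Y=\langle Y\rangle/Z(\langle Y\rangle)$. We write $x^H$ for the orbit of $x$ under conjugation by $H$. The \emph{radical} of a group is its largest solvable normal subgroup.

\begin{thm}[\cite{HV1,HV2}]\label{thm:HV}
Let $V_1,\dots,V_n$, $n\ge2$, be absolutely irreducible Yetter--Drinfeld modules, in any characteristic, over a non-abelian group generated by their supports. Join $i$ and $j$ if $c^2\ne\id$ on $V_i\ot V_j$, and suppose that this graph is connected. If $\dim\NA(\bigoplus V_i)<\infty$, then $\dim V_i\le4$ for all $i$, and $\dim V_i>2$ for at most one $i$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.2]{AHV}}]\label{thm:AHV}
Let $V$ be a Yetter--Drinfeld module over $\fie G$ whose support is a conjugacy class generating $G$, and let $\dim\NA(V)<\infty$. If the radical of $G$ is not the hypercenter, then $V$ has one of finitely many braidings, described in Table~\ref{tab:solvable}.
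\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{FK}}]\label{thm:FK}
If the support of a Yetter--Drinfeld module $V$ over $\fie G$ is isomorphic to $(12)^{\Sym_6}$, then $\dim\NA(V)=\infty$.
\end{thm}

\begin{defi}
A rack $Y$ is \emph{admissible} if there are a Yetter--Drinfeld module $V$ over some $\fie G$ with $\dim\NA(V)<\infty$ and a surjective rack map $\supp V\to Y$ such that $\Inn(\supp V)\to\Inn Y$ has solvable kernel. If $x$ is an automorphism of a group $Q$, the pair $(Q,x)$ is \emph{admissible} if the rack $x^Q\subseteq Q\rtimes\langle x\rangle$ is.
\end{defi}

Admissibility of a rack passes to subracks. Admissibility of $(Q,x)$ passes to $x$-invariant subgroups, and to quotients by $x$-invariant solvable normal subgroups.

\begin{lem}\label{lem:orbits}
Let $O$ be an orbit of an admissible rack $Y$. Suppose that $|O|\ge5$, or that every orbit of $Y$ has at least three elements. Then $O$ commutes with all other orbits. Moreover, either $O$ is a rack of Table~\ref{tab:solvable}, or $\langle O\rangle$ is non-solvable and its radical is its hypercenter.
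\end{lem}

\begin{proof}
Lift $O$ to an orbit $\tilde O$ of $\supp V$; the hypothesis lifts as well. Join two orbits of $\supp V$ if they do not commute. Apply Theorem~\ref{thm:HV} to the group generated by the connected component of $\tilde O$, choosing one irreducible submodule for each orbit. It shows that $\tilde O$ is isolated, and so it is a conjugacy class of $\langle\tilde O\rangle$. A nilpotent group generated by a conjugacy class is cyclic. Thus Theorem~\ref{thm:AHV} gives the alternative for $\tilde O$. It descends to $O$, because the kernel is solvable and the table contains every quotient of its members with at least three elements.
\end{proof}

All orbits of the rack $x^Q$ have the same size as $x^{[Q,x]}$. This gives the following.

\begin{cor}\label{cor:local}
Let $(Q,x)$ be admissible with $Q$ solvable. Then $x^{[Q,x]}$ has at most two elements or is a rack of Table~\ref{tab:solvable}. If $Q$ is abelian, then $|[Q,x,x]|\le7$.
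\end{cor}

From now on, in a pair $(S,x)$ the group $S$ is non-abelian simple and $1\ne x\in\Aut S$. Suppose that the pair is admissible. An orbit of $\supp V$ then generates a group whose quotient by the hypercenter is $S\langle x\rangle\le\Aut S$. The last term $E$ of its derived series is perfect, so it centralizes the hypercenter and is quasisimple. Write $x$ also for a lift in $\supp V$. By restriction we obtain a group $G=E\langle x\rangle$ and an irreducible Yetter--Drinfeld module $V$ over $G$ with support $X=x^E$ and $\dim\NA(V)<\infty$. We call $(G,V)$ a \emph{realization} of $(S,x)$. Note that $|X|\ge5$.

\section{Reduction to almost simple groups}\label{ss:almost}

\begin{lem}\label{lem:solvable}
A non-trivial automorphism $x$ of a finite group $K$ acts non-trivially on some $x$-invariant solvable subgroup.
\end{lem}

\begin{proof}
Let $K$ be a minimal counterexample. Then $C=C_K(x)$ contains every proper invariant subgroup. A normal subgroup centralized by $x$ is centralized by $[K,x]$. So if $[K,x]\ne K$, then $[K,x]$ is abelian, and $[K,x]\langle k\rangle$ with $k\notin C$ is a subgroup of the required kind. Hence $K=[K,x]$, and all proper invariant normal subgroups are central. Passing to $K/Z(K)$, we may assume that the radical of $K$ is trivial.

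Let $D$ be the centralizer of $x$ in $\hat K=K\langle x\rangle\le\Aut K$. Let $k\in K$ and $y=kxk^{-1}$, and suppose that $1\ne\sigma\in D\cap kDk^{-1}$. The proper invariant subgroup $C_K(\sigma)$ contains $x^{-1}y$, so $x^{-1}y\in C$. If $C=1$, then $y=x$ and $k\in C$. Otherwise $C$ is a proper $y$-invariant subgroup, so $C\le C_K(y)=kCk^{-1}$. Then $k$ lies in the proper invariant subgroup $N_K(C)$, and again $k\in C$. Thus $\hat K$ is a Frobenius group with complement $D$. Its kernel is nilpotent by Thompson's theorem. This is impossible, since $\hat K$ has trivial radical.
\end{proof}

\begin{pro}\label{pro:almost}
A non-trivial group with trivial radical that is generated by an admissible conjugacy class is almost simple. In particular, if $(K,x)$ is admissible, then $x$ cannot act non-trivially on each of two commuting $x$-invariant quasisimple subgroups of $K$.
\end{pro}

\begin{proof}
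Let $x$ be in the class. Suppose that $x$ permutes $m\ge2$ simple factors $S_1,\dots,S_m$ of the socle cyclically, and let $x^m$ induce $\theta$ on $S_1$. For a $\theta$-invariant solvable $Q\le S_1$, let $Q^m$ be the product of its $\langle x\rangle$-conjugates, and put $O=x^{[Q^m,x]}$. The group $[Q^m,x]$ projects onto $Q^{m-1}$ and contains $[Q,\theta]^m$, while $C_{Q^m}(x)\cong C_Q(\theta)$. By Corollary~\ref{cor:local},
\[
7\ge|O|\ge|Q|^{m-2}\,|[Q,\theta]|\,|Q:C_Q(\theta)|.
\]
If $\theta=1$, take $Q$ of prime order $r\ge5$. Then $|O|\ge r^2$ for $m\ge3$, and $O\cong\Aff(r,-1)$ for $m=2$. Both are excluded.

If $\theta\ne1$, take $Q$ from Lemma~\ref{lem:solvable}. Since $|[Q,\theta]|\ge|Q:C_Q(\theta)|\ge2$, we get $m=2$, $|Q:C_Q(\theta)|=2$ and $|[Q,\theta]|\in\{2,3\}$. If $|[Q,\theta]|=3$, then $|O|\ge6$ and $[Q,\theta]^2$ induces a non-trivial normal $3$-subgroup of $\Inn O$, contrary to the table. If $|[Q,\theta]|=2$, replace $Q$ by $\langle a\rangle[Q,\theta]$ for a $2$-element $a\in Q\setminus C_Q(\theta)$. Then $|O|\ge4$ and $\Inn O$ is a $2$-group, again contrary to the table.

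Hence every simple factor is normal, and $x$ acts non-trivially on each. Suppose that there are two, $S_1$ and $S_2$. Take a solvable invariant $Q\le S_1$ with $[Q,x]\ne1$. Every orbit of $x^{Q\times S_2}$ projects onto $x^{S_2}$, so no two of them commute. By Lemma~\ref{lem:orbits} there is only one orbit, whence $[Q,x,x]=[Q,x]$. The non-solvable group generated by this orbit therefore has the solvable normal subgroup $[Q,x]$ outside its hypercenter. This contradicts Lemma~\ref{lem:orbits}.
\end{proof}

\begin{pro}\label{pro:involutions}
If $(S,x)$ is admissible and $x^2=1$, then $S\cong\Alt_5$ and $x$ is a transposition.
\end{pro}

\begin{proof}
Put $X=x^S\subseteq\Aut S$. We use Lemma~\ref{lem:orbits} throughout. The only racks of involutions in the table are $\Aff(3,2)$ and $(12)^{\Sym_4}$. Dihedral subgroups therefore show that $\ord(ab)\le4$ for $a,b\in X$.

\emph{Step 1. If $a,b,c\in X$, $\ord(ab)=4$ and $\ord(ac)=3$, then $L=\langle a,b,c\rangle$ is not solvable.}
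The orbit $O=a^L$ contains the distinct elements $a$, $c$, $aca$ and $bab$. If $|O|=4$, then $bab$ commutes with $O$ while its conjugate $a$ does not, which is absurd. So $|O|\ge5$ and $b\in O$. If $L$ were solvable, we would have $O\cong(12)^{\Sym_4}$, contradicting $\ord(ab)=4$.

Three elements of $X$, two of which commute, generate a quotient of a solvable finite or affine Coxeter group. Hence no element of $X$ has products of orders $3$ and $4$ with two commuting elements of $X$.

\emph{Step 2. The order $4$ does not occur.}
Let $\ord(ab)=4$, $a'=bab$ and $b'=aba$. By the Baer--Suzuki theorem there is $c\in X$ with $\ord(ac)=3$. By the last remark, $c$ commutes with neither $b$ nor $b'$, and $\ord(a'c)\ne4$.

If $\ord(bc)=4$, then $c'=bcb$ commutes with $c$. The group $\langle a,c,a',c'\rangle$ is a quotient of $\Sym_3\times\Sym_3$ or of the affine Weyl group of type $\tilde A_3$, and $b$ normalizes it. This contradicts Step 1.

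If $\ord(bc)=3$, the same remark gives $\ord(a'c)=\ord(b'c)=3$. Put $z=aa'=bb'$. Both $\langle a,c,a'\rangle$ and $\langle b,c,b'\rangle$ are quotients of $\Sym_4$, and the abelian group $\langle z,czc\rangle$ is normal in each. Modulo this group $a$ and $b$ commute. So $\langle a,b,c\rangle$ is solvable, again a contradiction.

\emph{Step 3.}
Choose elements of $X$ forming a Coxeter diagram $A_{n-1}$ with $n\ge3$ maximal. They generate $\Sym_n$; let $Y$ be its set of transpositions. If $Y\ne X$, some $y\in X\setminus Y$ does not commute with $Y$. Consider a triangle $\{(ij),(jk),(ik)\}$ that does not commute with $y$. Together with $y$ it generates a solvable group, and hence the rack $(12)^{\Sym_4}$. So $y$ commutes with exactly one member of the triangle.

It follows that the transpositions not commuting with $y$ form a complete bipartite graph on $\{1,\dots,n\}$. If one part is a point, then $y$ extends the diagram. Otherwise we find a diagram $D_4$, which gives an orbit of at least seven involutions in a solvable group. Both are impossible. Hence $X=Y$ and $n\ge5$.

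If $n\ge6$, take a realization of $(\Alt_6,(12))$. In its support, the preimage of $(12)^{\Sym_4}$ is a single orbit with six elements. So the support is isomorphic to $(12)^{\Sym_6}$, contrary to Theorem~\ref{thm:FK}.
\end{proof}

\section{Orders and reduction modulo primes}\label{ss:orders}

Fix a realization $(G,V)$ with $G=E\langle x\rangle$ and support $X$, and let $\ell$ be a prime. The module $V$ is defined over a number field. Let $R$ be the localization of its ring of integers at a prime above $\ell$, and let $\F$ be an algebraic closure of the residue field. Choose a graded $G$-stable $R$-lattice $V_R$, and let $\NA(V_R)$ be the $R$-subalgebra of $\NA(V)$ that it generates. Put
\[
V_\F=\F\ot_RV_R,\qquad \cA=\F\ot_R\NA(V_R).
\]
We use three facts from \cite[\S\S3--4]{HMV}. First, $\cA$ is a braided Hopf algebra with the Hilbert series of $\NA(V)$, and it maps onto $\NA(V_\F)$. Second, a Yetter--Drinfeld module of primitive elements in a finite-dimensional braided Hopf algebra has a finite-dimensional Nichols algebra. Third, the latter property passes to the direct sum of the composition factors.

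\begin{pro}\label{pro:good}
The module $V_\F$ is irreducible. The space $W$ of primitive elements of degree at least two in $\cA$ has central support, and $E$ acts trivially on it. If $Y\subsetneq X$ is a subrack, then the Nichols algebras of $V_Y=\bigoplus_{y\in Y}V_y$ and of its reduction have the same Hilbert series.
\end{pro}

\begin{proof}
Every composition factor of $V_\F$ has support $X$, and $|X|\ge5$. By Theorem~\ref{thm:HV} there is only one. The same theorem gives $c^2=\id$ on $V_\F\ot W_0$ for each composition factor $W_0$ of $W$. Then $X$ stabilizes every homogeneous line of $W_0$, so $W_0$ is one-dimensional of central degree. As $E$ is perfect, it acts trivially on $W$.

The subrack generated by the entries of a tuple is invariant under the braid group. Hence $\cA=\bigoplus_Z\cA_Z$, where $Z$ runs over the subracks of $X$, and the summands with $Z\subseteq Y$ form the reduction of $\NA(V_Y)$. If this is not a Nichols algebra, it contains some $0\ne w\in W$. Take $Z$ with $w_Z\ne0$. Since $E$ fixes $w$, all $E$-conjugates of $Z$ lie in $Y$. As $E$ is transitive on $X$, this forces $Y=X$.
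\end{proof}

For the rest of this section and in the next one, assume that $\dim V_x=1$. The orbits of the braid group $\mathbb{B}_n$ on $X^n$ are the \emph{Hurwitz orbits}. The \emph{product} of an orbit is the product of any of its tuples. For a Hurwitz orbit $O\subseteq X^2$, the map $(-c)^{|O|}$ acts on the corresponding part of $V\ot V$ by a scalar $\mu_O$. On this part $\det(1+c)=1-\mu_O$, and $\ker(1+c)$ is a line if $\mu_O=1$.

\begin{lem}\label{lem:cocycle}
\begin{enumerate}
\item The order of $\lambda$ is prime.
\item If $\mu_O\ne1$, then the order of $\mu_O$ is not a prime power.
\item If $y,z\in X$ are distinct and commute, then $c^2=\id$ on $V_y\ot V_z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\lambda\ne1$ and $\dim\NA(V_x)=\ord\lambda$. If this number is composite, it drops modulo any of its prime divisors, contrary to Proposition~\ref{pro:good}.

(2) If $\mu_O\ne1$ has $\ell$-power order, then $O$ contributes a primitive element of degree two to $\cA$. So the product of $O$ is central, and the entries of a pair in $O$ commute. They form a proper subrack whose Hilbert series drops, which is excluded.

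(3) Suppose that $c^2$ acts by $\xi\ne1$. By (2), $\ord\xi$ is not a prime power. Both vertices of the Dynkin diagram of $V_y\oplus V_z$ have the label $\lambda$, which has prime order. By \cite[Table 1]{H}, either $\lambda=-1$, or $\ord\xi=12$ and $\lambda=-\xi^2$. In the first case the Nichols algebra has dimension $4\ord\xi$, which drops modulo any prime divisor of $\ord\xi$. In the second case $\lambda\xi$ becomes $1$ in characteristic two, which gives a new quantum Serre relation. Both contradict Proposition~\ref{pro:good}.
\end{proof}

\begin{pro}\label{pro:cubic}
Suppose that $V$ has a basis $(v_y)_{y\in X}$ with $c(v_y\ot v_z)=-v_{y\triangleright z}\ot v_y$. Let $y_1,y_2,y_3\in X$, and suppose that $y_1y_2y_3$ has order $f>1$ in $G/Z(G)$. Then the Hurwitz orbit of $(y_1,y_2)$ has at most $6f$ elements.
\end{pro}

\begin{proof}
Let $O$ be the Hurwitz orbit of $(y_1,y_2,y_3)$, and let $a,b$ be the standard generators of $\mathbb{B}_3$. Over any field $K$, the quantum symmetrizer acts on the permutation module $KO$ as
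\[
\Sigma=(1-b+ab)(1-a)=(1-a+ba)(1-b).
\]
Hence $a\mapsto(1-a)u$, $b\mapsto(1-b)v$ extends to a $1$-cocycle $\mathbb{B}_3\to KO$ if and only if $\Sigma u=\Sigma v$. Let $\kappa$ be the number of cycles of $a$ on $O$. Then these cocycles, modulo coboundaries, form a space of dimension $\dim\ker\Sigma-2\kappa+1$.

Now $\mathbb{B}_3$ is the group of the trefoil knot, with meridians $a$ and $b$. So $O$ defines a connected covering $M\to S^3$ branched along the trefoil. The classes above are those that vanish on the lifts of the meridian, and so they form $H^1(M,K)$. Thus
\begin{equation}\label{eq:kernel}
\dim\ker\Sigma=\dim H^1(M,K)+2\kappa-1.
\end{equation}
The rank of $1+c$ does not depend on the characteristic. By \eqref{eq:kernel}, any $\ell$-torsion in $H_1(M,\Z)$ would therefore give a primitive element of degree three in $\cA$ with $G$-degree $y_1y_2y_3$. By Proposition~\ref{pro:good}, $H_1(M,\Z)$ is torsion-free.

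The trefoil is a regular fibre of a Seifert fibration of $S^3$ with Euler number $\pm1/6$. In the knot complement a regular fibre represents the central element $\theta=(ab)^3$. This element acts on $O$ as conjugation by $y_1y_2y_3$, say with $d$ cycles of length $f_0$, where $f_0$ divides $f$. The fibration lifts to $M$, and the covering has degree $f_0$ on regular fibres and degree $d$ on the oriented base. By \cite[Theorem 1.2]{NR}, the Euler number of $M$ is $\pm d/6f_0$. The standard presentation of the homology of a Seifert manifold then gives
\begin{equation}\label{eq:torsion}
|\operatorname{Tors}H_1(M,\Z)|=\frac{d}{6f_0}\prod_i m_i,
\end{equation}
where the $m_i$ are the multiplicities of the exceptional fibres.

Let $s$ be the size of the Hurwitz orbit of $(y_1,y_2)$, that is, the length of the $a$-cycle through $(y_1,y_2,y_3)$. This cycle induces a cycle of length $w\le d$ on $O/\langle\theta\rangle$. The corresponding component of the preimage of the trefoil is a fibre of multiplicity $s/w$. Hence \eqref{eq:torsion} gives $1\ge s/6f_0$.
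\end{proof}

\section{A criterion in positive characteristic}\label{ss:positive}

We keep the notation of Section~\ref{ss:orders}. Let $\sigma$ be an automorphism of $G$ of order $\ell$ that is inner or fixes $C_G(x)$ pointwise. Then $\sigma$ acts with order $\ell$ on $V_\F$, compatibly with its action on $G$. In the first case rescale the action of a group element inducing $\sigma$. In the second use that $V_\F$ is induced from $C_G(x)$.

By \cite[\S2]{FK}, there is a braided monoidal functor $\Phi$ from $\sigma$-equivariant Yetter--Drinfeld modules over $\F G$ to Yetter--Drinfeld modules over the fixed subgroup $G^\sigma$ in the Verlinde category $\mathrm{Ver}_\ell$. On underlying $\langle\sigma\rangle$-modules it is the semisimplification functor. It kills free modules, and it sends the Jordan blocks of sizes $1$ and $\ell-1$ to lines. For odd $\ell$ these are the even and the odd line of the subcategory of super vector spaces \cite{O}.

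\begin{defi}
A Hurwitz orbit is \emph{$\sigma$-special} if it is of one of the following types:
\begin{enumerate}
\item[(a)] $\{y\}$, where $\sigma(y)=y$;
\item[(b)] a $\sigma$-stable orbit $O\subseteq X^2$ with $\mu_O=1$ on which $\sigma$ has no fixed point;
\item[(c)] the orderings of $\ell$ distinct commuting elements of $X$ that $\sigma$ permutes cyclically.
\end{enumerate}
\end{defi}

\begin{pro}\label{pro:star}
Let $g$ be the product of a $\sigma$-special orbit, and let $\cO$ be a set of $\sigma$-special orbits that is stable under conjugation by $g$. Suppose that $g$ and the products of the members of $\cO$ generate an abelian group $\Gamma$, and that no cycle of $g$ on $\cO$ has length $\ell^i$ with $i\ge0$. Then $|\cO|\le16$.
\end{pro}

\begin{proof}
The Nichols algebra $B=\NA(V_\F)$ is a direct sum of subspaces $B_O$ indexed by the Hurwitz orbits. We claim that $\Phi(B_O)$ is a line of primitive elements in the Hopf algebra $\Phi(B)$ whenever $O$ is special.

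For type (a) this is clear. For type (b), $B_O$ is the quotient of the free $\langle\sigma\rangle$-module $(V_\F\ot V_\F)_O$ by a line. So it is the sum of a free module and a Jordan block of size $\ell-1$. The component $\Delta_{1,1}$ of the coproduct maps it into the free module $(V_\F\ot V_\F)_O$, and is therefore killed by $\Phi$. For type (c), $B_O$ is a line by Lemma~\ref{lem:cocycle}(3). For $0<i<\ell$, the component $\Delta_{i,\ell-i}$ maps it into a sum of lines indexed by the $i$-element subsets of an $\ell$-element set. This sum is free, which proves the claim.

Let $P$ be the sum of the lines $\Phi(B_O)$ over all special orbits with product in $\Gamma$. It is a Yetter--Drinfeld module over $\Gamma$ in super vector spaces, or in vector spaces if $\ell=2$. The sum of its composition factors is therefore of diagonal type, with a finite-dimensional Nichols algebra. If the factors have degrees $g_i\in\Gamma$ and characters $\chi_i$, then $i\ne j$ are adjacent in the Dynkin diagram exactly when $\chi_i(g_j)\chi_j(g_i)\ne1$.

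Fix $i$ with $g_i=g$. Consider a cycle of $g$ on $\cO$ of length $n$, and let $h$ be the common product of its members. On the corresponding lines $g$ has characteristic polynomial $t^n-\gamma$ with $\gamma\ne0$. Since $n$ is not a power of $\ell$, at least half of the roots, counted with multiplicity, differ from $\chi_i(h)^{-1}$. Hence $i$ has at least $|\cO|/2-1$ neighbours.

The Weyl groupoid of a finite-dimensional Nichols algebra of diagonal type is finite. By the classification in \cite{CH}, an irreducible finite Weyl groupoid has rank at most $8$ or belongs to the classical series, whose diagrams have valency at most $3$. So $i$ has at most $7$ neighbours.
\end{proof}

\section{The minimal cases}\label{ss:minimal}

Let $(G,V)$ be a realization. Put $Z=Z(G)$, and let $\omega$ be the character by which $Z$ acts on $V$. If $\dim V_x=1$, let $\chi$ be the character of $C_G(x)$ on $V_x$. We say that the realization is \emph{separated} if $\dim V_x=1$ and $C_G(y)\cap C_G(z)=Z$ for all non-commuting $y,z\in X$. Let $\cN\subseteq G/Z$ be the set of images of the products of such pairs.

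Suppose that the realization is separated. Let $O$ be the Hurwitz orbit of a non-commuting pair $(y,z)$, and let $k$ be the order of $u=yz$ modulo $Z$. On $V_y\ot V_z$ we have $c^2=\lambda^{-2}u$. Hence either $|O|=2k$, or $k$ is odd and $|O|=k$. Moreover,
\begin{equation}\label{eq:mu}
\mu_O^{2k/|O|}=\lambda^{-2k}\omega(u^k)^2 .
\end{equation}
If the right-hand side is $1$, then $\mu_O=\pm1$, and so $\mu_O=1$ by Lemma~\ref{lem:cocycle}(2).

\begin{lem}\label{lem:cyclic}
Suppose that $(G,V)$ is separated and that $\mu_O=1$ for all orbits of non-commuting pairs. Let $g\in\cN$ and $\langle g\rangle=D\times D'$, where $D,D'\ne1$ and $|D'|$ is odd. If $\cN$ contains $j$ generators of $D$, then $j|D'|\le16$.
\end{lem}

\begin{proof}
Let $\sigma\in D$ have prime order $\ell$. If the product of a non-commuting pair generates a subgroup of $G/Z$ containing $\sigma$, then its orbit is $\sigma$-special of type (b). Let $\cO$ consist of those orbits whose product generates $D$. The stabilizer in $G/Z$ of $O\in\cO$ acts freely on $O$, so its order divides $2|D|$. Thus $D'$ acts freely on $\cO$ and $|\cO|\ge j|D'|$. The preimage of $\langle g\rangle$ in $G$ is abelian, so Proposition~\ref{pro:star} applies.
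\end{proof}

When $x$ induces an inner automorphism of $S$, we write $x=x_0\zeta$ with $x_0\in E$ and $\zeta\in Z$.

\begin{pro}\label{pro:cycles}
If $p\ge23$ is prime and $x$ is a $p$-cycle, then $(\Alt_p,x)$ is not admissible.
\end{pro}

\begin{proof}
In a realization we may take $x_0$ of order $p$. Then $C_G(x)=\langle x_0\rangle Z$ is abelian, and the realization is separated. Put $\eta=\chi(x_0)$. By Lemma~\ref{lem:cocycle}(3), $\lambda^2\eta^{j+1/j-2}=1$ for all squares $j\ne1$ in $\F_p^\times$. Hence $\eta=1$ and $\lambda=\omega(\zeta)=-1$. Since $|Z(E)|\le2$, the right-hand side of \eqref{eq:mu} is always $1$.

Write $x^{-1}=(1\,2\cdots p)$ in $\Alt_p$. Move one letter of this cyclic word past the next letter, or past the next two. The two resulting $p$-cycles $y$ are not conjugate in $\Alt_p$, so one of them is conjugate to $x$. In both cases $xy$ is a $3$-cycle. If we also reverse $16$ consecutive letters elsewhere in the word, then $xy$ acquires a disjoint $17$-cycle. So $\cN$ contains all elements of these two cycle types. Lemma~\ref{lem:cyclic} with $|D|=3$ and $|D'|=17$ gives a contradiction.
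\end{proof}

\begin{pro}\label{pro:unipotent}
The pair $(S,x)$ is not admissible in the following cases:
\begin{enumerate}
\item $S=\PSL_2(q)$ with $q>49$ odd, and $x\in S$ is unipotent;
\item $S={}^2G_2(q)$ with $q>27$, and $x$ is central in a Sylow $3$-subgroup $U$ of $S$.
\end{enumerate}
\end{pro}

\begin{proof}
(1) For $0\ne v\in\F_q^2$ let $t_v(w)=w+\langle v,w\rangle v$, where the form is symplectic. After rescaling the form, $X$ consists of the elements $t_v\zeta$. The centralizer of $x$ is abelian, and $\chi$ restricts to an additive character $\psi$ of the root subgroup $\F_q$. By Lemma~\ref{lem:cocycle}(3),
\[
\omega(\zeta)^2\psi(a^2+a^{-2})=1\qquad(a\ne0,\pm1).
\]
If $\psi\ne1$, Weil's bound $|\sum_{a\ne0}\psi(a^2+a^{-2})|\le4\sqrt q$ gives $q\le25$. So $\psi=1$ and $\lambda=\omega(\zeta)=-1$.

Thus $V$ is spanned by vectors $[v]$ with $[-v]=\epsilon[v]$ for a sign $\epsilon$, and $c([v]\ot[w])=-[t_vw]\ot[v]$. If $\langle v,w\rangle=1$, then $(-c)^3([v]\ot[w])=[v]\ot[-w]$. Hence $\epsilon=1$ by Lemma~\ref{lem:cocycle}(2), and Proposition~\ref{pro:cubic} applies.

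Choose $v,w$ with $\langle v,w\rangle=\gamma+\gamma^{-1}$, where $\gamma$ generates $\F_q^\times$. Then $u=t_vt_w$ has eigenvalues $-\gamma^{\pm2}$. So the Hurwitz orbit of the pair has at least $(q-1)/4>12$ elements. We have $\operatorname{tr}(ut_{v'})=\operatorname{tr}u+\langle v',uv'\rangle$, and the hyperbolic quadratic form $\langle v',uv'\rangle$ takes every value on non-zero vectors. Hence some $ut_{v'}$ has order two in $S$. This contradicts Proposition~\ref{pro:cubic}.

(2) We use the following facts from \cite{W}. Distinct conjugates of $U$ meet trivially, and $S$ permutes them doubly transitively. A two-point stabilizer $H$ is cyclic of order $q-1$, and the elements interchanging the two points are involutions. If $H$ normalizes $U$, then $C_U(H)=1$ and $H$ is regular on $Z(U)\setminus\{1\}$. Finally, $Z(U)\le U'$.

The Schur multiplier of $S$ is trivial, so $G=S\times\langle\zeta\rangle$ and $C_G(x)=U\times\langle\zeta\rangle$. Since $V_\F$ is irreducible for $\ell=3$, we have $\dim V_x=1$. Hence the realization is separated and $\chi(Z(U))=1$. Lemma~\ref{lem:cocycle}(3) gives $\lambda=\omega(\zeta)=-1$, so the right-hand side of \eqref{eq:mu} is $1$.

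Let $x_0$ map the point $\alpha$ to $\beta\ne\alpha$, and let $t$ interchange $\alpha$ and $\beta$. Then $\tau=x_0t$ fixes $\beta$. By varying $t$ in its coset of the two-point stabilizer, we can make $\tau$ conjugate to a generator of $H$. Let $\sigma$ be the involution in $\langle\tau\rangle$. The braiding acts on the Hurwitz orbit of $(x,txt)$ as conjugation by $\tau$. So this orbit is $\sigma$-special of type (b), with product $g=\tau^2\zeta^2$.

The $q-1$ elements of $X$ fixing $\beta$ commute, and $\langle\tau\rangle$ permutes them regularly. They form $(q-1)/2$ special orbits of type (c), with product $\zeta^2$. The element $g$ permutes these in a single cycle of odd length greater than $16$. This contradicts Proposition~\ref{pro:star}.
\end{proof}

For $S$ of Lie type over $\F_q$ in characteristic $p$, write $S=O^{p'}(\bG^F)$, with $\bG$ simple adjoint and $F$ a Steinberg endomorphism. Our reference for these groups is \cite{GLS}. Call $x\in\Aut S$ \emph{elliptic} if it normalizes no proper parabolic subgroup. By the Borel--Tits theorem, this means that $x$ normalizes no non-trivial $p$-subgroup of $S$. The property therefore passes to invariant subgroups of Lie type in characteristic $p$. Call an $F$-stable maximal torus $\bT$ \emph{isolated} if no $F$-stable connected reductive subgroup lies strictly between $\bT$ and $\bG$.

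\begin{pro}\label{pro:tori}
Fix $r_0$. There are only finitely many admissible pairs $(S,x)$ in which $x$ is an elliptic element of an isolated torus, and $\bG$ has rank at most $r_0$ or type $A_{r-1}$ with $r$ prime.
\end{pro}

\begin{proof}
Let $(G,V)$ be a realization with $|S|$ large, and put $T=\bT^F$. By Proposition~\ref{pro:involutions}, $x$ has order greater than two in $\Aut S$. The group $E$ is a quotient of the simply connected form of $S$, on which $x$ acts through the torus. Hence the preimage of $T$ in $G$ is abelian, and $G/Z=S\langle x\rangle$.

Every $1\ne t\in T$ has connected centralizer $\bT$. So distinct conjugates of $T$ meet trivially. A regular element of an adjoint group has order at least the Coxeter number, and $|\bG^F:S|$ divides $|T|$. This leaves three cases:
\begin{enumerate}
\item[(i)] $S=\PSL_r^\epsilon(q)$, linear or unitary, where $r$ is an odd prime dividing $q-\epsilon$;
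\item[(ii)] $S=\PSL_2(q)$ with $q$ odd;
\item[(iii)] $S=\bG^F$, and $|T|$ is odd.
\end{enumerate}

\emph{Step 1. Case (i).}
Here $T$ is cyclic of order $(q^r-\epsilon)/(q-\epsilon)$, which is divisible by $r$ exactly once. Let $\sigma\in T$ have order $r$. A lift of $\sigma$ has characteristic polynomial $t^r-a$. So $\sigma$ is conjugate in $\bG^F$ to a monomial matrix permuting the coordinates cyclically. By surjectivity of the norm, it is also conjugate to an element of $N(T)\setminus T$.

If $x$ maps into $\langle\sigma\rangle$, it normalizes a conjugate $Q$ of the diagonal subgroup of $S$ with $|[Q,x,x]|\ge(q-\epsilon)^{r-1}/r^3$. Since $r\le q-\epsilon$, Corollary~\ref{cor:local} bounds $|S|$.

Otherwise $C_G(x)$ is the preimage of $T$, so $\dim V_x=1$ and $X$ embeds in $\bG^F$. The action of $T$ on $E$ extends to $G$, fixing $C_G(x)$ pointwise. The element $\sigma$ normalizes a conjugate $T'\ne T$ and permutes cyclically the $r$ elements of $X$ over $T'$. These form a special orbit of type (c) with central product. Its stabilizer in $T$ is $\langle\sigma\rangle$. So it has $|T|/r$ conjugates under $T$, which $x$ permutes in non-trivial cycles of length prime to $r$. As $\{x\}$ is special of type (a), Proposition~\ref{pro:star} gives $|T|\le16r$. This bounds $|S|$.

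\emph{Step 2. The set $\cN$ in cases (ii) and (iii).}
In case (iii), $S$ is isomorphic to its simply connected form, so $C_S(t)=T$ for $1\ne t\in T$. Thus $N_S(T)/T$ acts freely on $T\setminus\{1\}$. Its order $k_0$ is prime to $|T|$, and $k_0>1$ because $S$ is not a Frobenius group. In case (ii) put $k_0=2$. In both cases the realization is separated, and exactly $k_0$ elements of $X$ lie over $T$. Moreover, $k_0$ is bounded in terms of $r_0$ or equals $r$.

Every semisimple $1\ne u\in S$ is a product of two conjugates of the image of $x$. In case (iii) this is Gow's theorem \cite{Gow}. We also need his counting argument. The number of factorizations is
\begin{equation}\label{eq:count}
\frac{1}{|T|^2}\sum_{\psi\in\operatorname{Irr}(\bG^F)}\frac{|\bG^F|}{\psi(1)}\,\psi(x)^2\,\overline{\psi(u)}.
\end{equation}
Modulo a prime above $p$, only characters of defect zero contribute. These are the Steinberg character and, in case (ii), its twist by the sign, which contributes the same amount. So \eqref{eq:count} is prime to $p$ whenever $u$ is regular semisimple. This proves the assertion in case (ii) too.

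Consequently $\cN$ contains every semisimple element of $S$ that is not conjugate into $T$. It also contains all but at most $k_0^2$ of the non-trivial elements of $T\cap S$.

\emph{Step 3. We have $\mu_O=1$ for every non-commuting pair.}
In case (ii), let $x'$ be the other element of $X$ over $T$. Then $xx'\in Z$, and Lemma~\ref{lem:cocycle}(3) says that $\omega(xx')^2=\lambda^2$. In \eqref{eq:mu} we have $u^k\in(xx')^kZ(E)$, so the right-hand side is $1$.

In case (iii) we have $G=S\times\langle\zeta\rangle$. Put $\eta=\chi(x_0)$ and $\nu=\lambda\eta^{-2}$. The right-hand side of \eqref{eq:mu} is $\nu^{2k}$. Lemma~\ref{lem:cocycle}(3) gives
\[
\lambda^2\,\chi\big(w(x_0)\,w^{-1}(x_0)\big)=\eta^2\qquad(1\ne w\in N_S(T)/T).
\]
So the order of $\lambda^2$ divides $|T|$. The product of all $w(x_0)$ is trivial. Multiplying the equations therefore gives $\lambda^{2k_0-2}=\eta^{2k_0}$, whence $\eta\in\langle\lambda^2\rangle$. We are done if $\lambda=-1$ or $\nu=1$. Otherwise, by Lemma~\ref{lem:cocycle}(1), $\lambda$ and $\nu$ have the same odd prime order $N$, and $N$ divides $|T|$.

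If $p$ is odd, $\cN$ contains an involution. A corresponding orbit has four elements and $\mu_O=\nu^4$, contrary to Lemma~\ref{lem:cocycle}(2).

If $p=2$, choose $u\in T$ of order $k$ divisible by $N$ that is not a product of two commuting conjugates of $x_0$. This is possible since $|T|/k_0^2$ is large. As \eqref{eq:count} is odd, some orbit $O$ with product $u\zeta^2$ has odd size $k$. Then $\mu_O^2=1$. All values of $\chi$ have odd order, and hence so does the scalar $c^k=-\mu_O$. Thus $\mu_O=-1$, again contrary to Lemma~\ref{lem:cocycle}(2).

\emph{Step 4. Conclusion.}
We choose a semisimple $g\in S$ whose order $n$ is large and is not a prime power. Unless $S$ is a Suzuki group, it involves $\PSL_2(q_1)$ with $q_1=q$. In type $A_{r-1}$ with $r$ odd we may take $q_1=q^{(r-1)/2}$. If both numbers $(q_1\pm1)/\gcd(2,q_1-1)$ were prime powers, divisibility by $2$ and $3$ would give a large solution of $|2^a-3^b|=1$, and there is none. For a Suzuki group use the torus order $q\pm\sqrt{2q}+1$ that is divisible by $5$; its $5$-part is at most $5\log_2q$. In all cases we may assume that Euler's function satisfies $\varphi(d)>k_0^2+16$ for every $d\ge\sqrt n$.

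Suppose that $g$ is not conjugate into $T$. Then neither is any non-trivial power of $g$. Lemma~\ref{lem:cyclic}, with $D'$ a Sylow subgroup of odd order, gives $\varphi(n)\le16$.

So let $g\in T$. Replacing $g$ by another generator of $\langle g\rangle$, we may assume that $g\in\cN$. If $n$ is odd, let $D'$ be the smallest non-trivial Sylow subgroup of $\langle g\rangle$. Then $|D|\ge\sqrt n$, but Lemma~\ref{lem:cyclic} gives $\varphi(|D|)-k_0^2\le16$.

If $n$ is even, we are in case (ii). The involution $\sigma\in\langle g\rangle$ inverts the image of some $y\in X$. So $y$ and $\sigma(y)$ form a special orbit of type (c) with central product. Its stabilizer in $\langle g\rangle$ is $\langle\sigma\rangle$, and $n/2$ is not a power of two. As $g$ is the image of the product of a special orbit of type (b), Proposition~\ref{pro:star} gives $n\le32$. Each case is a contradiction.
\end{proof}

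\section{Proof of Theorem~\ref{thm:odd}}\label{ss:odd}

Suppose that $\dim\NA(V)<\infty$. If the radical of $G$ is not the hypercenter, then $\dim V\in\{3,5,7\}$ by Theorem~\ref{thm:AHV}, and the main theorem of \cite{HMV} identifies $V$. Otherwise Proposition~\ref{pro:almost} gives an admissible pair $(S,x)$ such that $|x^S|$ divides $\dim V$. So $x$ centralizes a Sylow $2$-subgroup $P$ of $S$. We show that no such pair exists. Take one with $|S|$ minimal. By Proposition~\ref{pro:involutions}, $x^2\ne1$.

For alternating groups, $C_{\Aut S}(P)$ has exponent two. The same holds for the sporadic groups and the Tits group, by the centralizer orders in \cite{Atlas}. For Lie type in characteristic two, $C_{\Aut S}(P)=Z(P)$ is elementary abelian \cite[\S\S3.1, 3.3]{GLS}. Hence $S$ is of Lie type over $\F_q$ in odd characteristic $p$, and is isomorphic to none of the preceding groups.

\emph{Suppose that $S=\PSL_2(q)$.} The centralizer of $P$ in $\PGL_2(q)$ is the elementary abelian group $Z(P)$. If $q=q_1^4$, the maps $t\mapsto t^{\pm q_1}$ are non-trivial on the $2$-part of the split torus of $S$. So the order of $x$ modulo $\PGL_2(q)$ is not divisible by four. If $q$ is a square, some field involution centralizes $P$, since its centralizer has odd index in $S$. Therefore the $2$-part of $x$ has order at most two.

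The odd part $\phi$ of $x$ thus has order $d>1$, and $\langle\phi\rangle\cap\PGL_2(q)=1$. By Lang's theorem, $\phi$ is conjugate to a field automorphism, and $q=q_0^d$. On the $q_0+1$ fixed points of $\phi$ on the projective line, $x$ acts with order at most two. So $x$ normalizes a split torus $Q$ on which $\phi$ acts as a field automorphism. Then
\[
|[Q,x,x]|\ge|[Q,\phi,\phi]|=\frac{q_0^d-1}{(q_0-1)\gcd(d,q_0-1)}>7,
\]
contrary to Corollary~\ref{cor:local}.

\emph{The other groups.} Let $z\in P$ be an involution such that $P\cap C_S(z)$ is a Sylow subgroup of $C_S(z)$. The group $O^{p'}(C_S(z))$ is a central product of groups of Lie type, its Lie components \cite[\S\S4.2, 4.5]{GLS}. The automorphism $x$ permutes them and centralizes a Sylow $2$-subgroup of each, so it normalizes each. By minimality it centralizes those that are quasisimple. It also centralizes those isomorphic to $\SL_2(3)$, since $\Aut\SL_2(3)$ acts faithfully on the quaternion subgroup.

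If $S={}^2G_2(q)$, it follows that $x$ centralizes $C_S(z)=\langle z\rangle\times\PSL_2(q)$ for all involutions $z\in P$. These subgroups generate $S$, a contradiction.

In the remaining cases choose $z$ so that a long root subgroup $K\cong\SL_2(q)$ is a Lie component. Then $x$ centralizes a long root group $R\le K$. So it normalizes the unipotent radical $U$ of the parabolic subgroup $N_S(R)$. By Corollary~\ref{cor:local}, $x$ centralizes a subgroup of index at most $p$ in $[U,x]$.

Let $y$ be the $p'$-part of $x$. Then $y$ centralizes a normal subgroup of index at most $p$ in $[U,y]=[U,y,y]$, and this subgroup must be central in $[U,y]$. So $[U,y]$ is abelian, $y$ has no non-trivial fixed point on it, and $|[U,y]|\le p$. In particular $[U,y]\le Z(U)$. If $p>3$, then $Z(U)=R$, so $[U,y]=1$. If $p=3$, then $y^2$ centralizes $U$. Since $C_{\Aut S}(U)$ is a $p$-group, $y^2=1$ in both cases.

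Hence the $p$-part $v$ of $x$ is non-trivial. By the description of centralizers of Sylow $2$-subgroups in \cite{KM}, the order of $C_S(P)$ is prime to $p$. So $v$ is an outer automorphism. It centralizes $K$, so it induces no field automorphism of $\F_q$. This forces $p=3$ and $S$ of type $D_4$ or ${}^3D_4$, with $v$ a triality. But a triality either permutes three Lie components of $C_S(z)$ or induces a field automorphism of the component $\SL_2(q^3)$. This contradiction proves the theorem. \qed

\section{Proof of Theorem~\ref{thm:finite}}\label{ss:finite}

We first prove the following statement.

\begin{thm}\label{thm:pairs}
There are only finitely many admissible pairs $(S,x)$.
\end{thm}

Let $S=\Alt_n$ with $n$ large. By \cite[Theorem 4.1]{AFGV}, the rack $x^S$ is of type D unless $x$ is a transposition, a $3$-cycle, or a cycle of prime length at least $n-1$. Racks of type D and their covers support only infinite-dimensional Nichols algebras, so they are not admissible. The $3$-cycles of $\Alt_4$ form two non-commuting orbits of size four, contrary to Lemma~\ref{lem:orbits}. The other cases are excluded by Propositions~\ref{pro:involutions} and~\ref{pro:cycles}.

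So let $(S,x)$ be admissible with $S=O^{p'}(\bG^F)$. Extend $x$ to a bijective endomorphism of $\bG$ commuting with $F$, and let $A$ be the group generated by this extension and $F$; see \cite[\S2.5]{GLS}. Then $A/\langle F\rangle\cong\langle x\rangle$ and $A=A_0\times\langle F_0\rangle$. Here $A_0$ is a finite cyclic group of algebraic automorphisms and $F_0$ is a Steinberg endomorphism.

\begin{lem}\label{lem:dichotomy}
\begin{enumerate}
\item If $x$ normalizes a proper parabolic subgroup $P$, then it centralizes every quasisimple component of $P/O_p(P)$.
\item If $x$ is elliptic, then $A$ stabilizes a maximal torus $\bT$, and $A_0$ stabilizes a Borel subgroup containing $\bT$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The group $P\langle x\rangle\le\Aut S$ has no components, since its generalized Fitting subgroup is a $p$-group \cite[\S3.1]{GLS}. Each orbit of $x^P$ generates a subnormal subgroup of it. A non-solvable group whose radical is its hypercenter has a component. So by Lemma~\ref{lem:orbits} the group $\langle x^P\rangle$ is solvable. A solvable normal subgroup centralizes all components.

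(2) Let $\mathbf D=C_{\bG}(A_0)^\circ$. If $\mathbf D$ were not a torus, it would contain a non-trivial $F_0$-fixed unipotent element. This element would lie in $C_S(x)$, contrary to ellipticity. So $\mathbf D$ is a torus and $\bT=C_{\bG}(\mathbf D)$ is connected reductive. A generator of $A_0$ has finitely many fixed points on the derived group of $\bT$, which is therefore trivial \cite[10.12]{St}. Thus $\bT$ is a maximal torus. A regular cocharacter of $\mathbf D$ defines the required Borel subgroup.
\end{proof}

\subsection{The rank is bounded}
Suppose that $S$ is classical of large rank.

Assume first that $x$ is not elliptic. Let $P$ be a minimal $x$-stable parabolic subgroup, of type $J$. By Lemma~\ref{lem:dichotomy}(1) and minimality, $P/O_p(P)$ has no quasisimple Lie component. So $J$ contains no connected subdiagram with three nodes. For each node $i$ we can therefore delete an $x$-orbit of nodes outside $J$ and far from $i$. This gives an $x$-stable proper parabolic $P'\ge P$ in which $i$ belongs to a quasisimple component. Since $x$ centralizes that component, minimality shows that $i\notin J$.

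Hence $P$ is a Borel subgroup, and $x$ fixes all Borel subgroups adjacent to $P$ in the building. The same applies to each of those. As the building is connected, $x=1$, a contradiction.

So $x$ is elliptic. Take $\bT$ from Lemma~\ref{lem:dichotomy}(2). In the usual coordinates $A$ acts on $\Z^n$ by signed permutations multiplied by powers of $p$, and $A_0$ has orbits of size at most two on the coordinates. An $A$-stable set $I$ of at least five coordinates defines an $x$-invariant quasisimple subgroup $S_I$; in type $B$ we use only the long roots. As $x$ is elliptic, it acts non-trivially on $S_I$. Disjoint sets give commuting subgroups. By Proposition~\ref{pro:almost}, some $A$-orbit $I$ therefore contains all but at most four coordinates. From now on let $n=|I|$, and put $M=\Z^I/(F-1)\Z^I$.

Let $\Lambda$ be the coroot lattice. The group $\Lambda/(F-1)\Lambda$ maps onto $\bT\cap S$ with kernel of order at most $q+1$. It maps to $M$ with cokernel of order at most $q+1$. Every endomorphism $\alpha\in A$ acts on $M$ as a power of $x$. So Corollary~\ref{cor:local} gives
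\begin{equation}\label{eq:M}
|(\alpha-1)^2M|\le7(q+1)^2.
\end{equation}

Let $F$ have $j$ cycles of length $d$ on $I$. Then $M$ is a sum of $j$ cyclic groups of the same order $e=q^d\pm1$, which $x$ permutes transitively. If $e=1$, then $q=2$ and $d=1$. In that case $A=A_0\times\langle F\rangle$, which is not transitive on $I$. So $e\ge q^{d/2}$. The group $M/(x-1)^2M$ is generated by two elements $v$ and $(x-1)v$, and $j(x-1)v=(x^j-1)v\in\Z v$ in it. Hence
\[
|(x-1)^2M|\ge e^{j-1}/\min(e,j).
\]
For $j\ge2$ and large $n$ this contradicts \eqref{eq:M}. So $j=1$.

The stabilizer in $A$ of a coordinate now acts on $\Z^I$ by scalars $\pm p^i$. The scalar $-1$ is excluded by \eqref{eq:M}. So these scalars are the powers of an integer $\beta$, and $F^n=\beta^m$ for some $m\ge1$. If $m\ge2$, then
\[
|(\beta-1)^2M|\ge\frac1m\left|\frac{\beta^m-1}{\beta-1}\right|\ge\frac{q^{n/2}-1}{n\log_2q},
\]
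contrary to \eqref{eq:M}. Hence $A$ acts on $\Z^I$ through $\langle F\rangle$. This means that $x$ acts on $S_I$ as an element of the torus.

Write $F=qw$ on $\Z^I$. Suppose that, after sign changes, $w$ or $-w$ is a cyclic permutation. Take a prime $r$ dividing $n$, and the roots $e_a-e_b$ with $a\equiv b\bmod n/r$. They give an $x$-invariant subgroup of type $A_{r-1}$ over $\F_{q^{n/r}}$. Otherwise the type is not $A$, $n$ is even and $w^n=-1$. Then the roots $\pm e_a\pm e_{a+n/2}$, or $\pm2e_a$ in type $C$, give a subgroup of type $A_1$ over $\F_{q^n}$. In both cases $x$ acts on the subgroup as an elliptic element of an isolated torus. Proposition~\ref{pro:tori} bounds $n$.

\subsection{The field is bounded}
Now let the rank be bounded and $q$ large. If $x$ is not elliptic, Lemma~\ref{lem:dichotomy}(1) shows that it normalizes a Borel subgroup $B$. In that case let $\bT$ be the quotient of the corresponding algebraic Borel subgroup by its unipotent radical. If $x$ is elliptic, take $\bT$ from Lemma~\ref{lem:dichotomy}(2).

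In both cases $A$ acts on the coroot lattice $\Lambda$. By Corollary~\ref{cor:local} there is a bounded integer $h\geq1$ such that $h(\alpha-1)^2(F-1)^{-1}$ is an integer matrix for all endomorphisms $\alpha\in A$. All eigenvalues of $F$ have the same absolute value $\rho\in\{q,\sqrt q\}$. For $\alpha\in A_0$, the eigenvalues of this integer matrix have absolute value less than one, so they vanish. Thus $A_0$ acts trivially on $\Lambda$, and $F=F_0^m$ on $\Lambda$ with $m\le2\log_2\rho$.

Put $\Psi=1+F_0+\dots+F_0^{m-1}$. The matrix $h(F_0-1)\Psi^{-1}$ is integral, and $\Psi\equiv m$ modulo $F_0-1$. Hence $hm\Psi^{-1}$ is integral. If $m\ge2$, the eigenvalues of $\Psi$ have absolute value at least $\sqrt\rho-1>hm$, which is impossible. So $m=1$. Thus $x\in\bG^F$, and $x\in\bT^F$ in the elliptic case.

In the elliptic case choose a minimal $F$-stable connected reductive subgroup properly containing $\bT$. Its simple factors are permuted transitively by $F$. It gives a quasisimple subgroup of $S$ over a large field, on which $x$ acts as an elliptic element of an isolated torus. This contradicts Proposition~\ref{pro:tori}.

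So $x$ normalizes $B$. If the building has rank at least two, apply Lemma~\ref{lem:dichotomy}(1) to the parabolic subgroups minimal over $B$. As before, $x$ fixes all adjacent Borel subgroups, and so $x=1$.

Hence $S$ is $\PSL_2(q)$, $\mathrm{PSU}_3(q)$, ${}^2B_2(q)$ or ${}^2G_2(q)$. Let $U=O_p(B)$. The torus $\bT^F$ acts faithfully by scalars on the field $U/U'$. So Corollary~\ref{cor:local} forces $x\in U$. For $\PSL_2(q)$ we conclude by Propositions~\ref{pro:involutions} and~\ref{pro:unipotent}(1).

In the other cases, if $x\notin U'$, then $x^B$ generates $U$ and $|x^U|\ge q/2$, contrary to Lemma~\ref{lem:orbits}. If $x\in U'$, then $x$ is an involution, or it lies in a subgroup $\SL_2(q)$ or $\PSL_2(q)$, or $S={}^2G_2(q)$ and $x\in Z(U)$. Propositions~\ref{pro:involutions} and~\ref{pro:unipotent} exclude all of these. This proves Theorem~\ref{thm:pairs}. \qed

\subsection{End of the proof}
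Let $V$ be as in Theorem~\ref{thm:finite}, and let $x\in\supp V$. By Theorem~\ref{thm:AHV} we may assume that the radical of $G$ is the hypercenter $Z^*$. By Proposition~\ref{pro:almost} and Theorem~\ref{thm:pairs}, the order of $G/Z^*$ is bounded.

All nilpotent quotients of $G$ are cyclic, so $[G',G]=G'$. Hence $G'$ centralizes $Z^*$, and $|G''|$ is bounded by Schur's theorem. On $G'/G''$ the endomorphism $x-1$ is surjective, hence injective. So $G'\cap Z^*\le G''$, and $|G'|$ is bounded.

The braided vector space $V$ is determined by $G'$, the automorphism of $G'$ induced by $x$, the irreducible $C_{G'}(x)$-module $V_x$, and $\lambda$. It remains to bound the order of $\lambda$. For this we pass to a realization, which has the same $\lambda$.

If $\dim V_x\ge2$, then $\lambda^6=1$ by \cite{H}. Let $\dim V_x=1$. By Lemma~\ref{lem:solvable} and Corollary~\ref{cor:local}, the support contains a rack of Table~\ref{tab:solvable} or two distinct commuting elements. In the first case Theorem~\ref{thm:AHV} leaves finitely many values of $\lambda$. In the second the two elements differ by an element of $G'$, so Lemma~\ref{lem:cocycle}(3) gives $\lambda^{2|G'|}=1$. This proves Theorem~\ref{thm:finite}. \qed

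\begin{proof}[Proof of Corollary~\ref{cor:collapse}]
Let $G$ be almost simple with socle $S$, and let $V\ne0$ satisfy $\dim\NA(V)<\infty$. Take $x\in\supp V$. Then $x\ne1$, since $\NA(V_1)$ is a symmetric algebra. So $(S,x)$ is admissible, and Theorem~\ref{thm:pairs} applies.
\end{proof}

\section{An example}\label{ss:example}

Formulas \eqref{eq:kernel} and \eqref{eq:torsion} hold for any of our racks with the constant cocycle $-1$. We test them on $X=(123)^{\Alt_4}$.

The twelve non-constant triples with product $1$ form one Hurwitz orbit. On it $a^3$ and $\theta$ act trivially, so $\mathbb{B}_3$ acts through the regular representation of $\Alt_4$. Thus $f_0=1$, $d=12$, and there are no exceptional fibres. By \eqref{eq:torsion}, the torsion subgroup of $H_1(M,\Z)$ has order two.

So this orbit carries exactly one additional cubic relation in characteristic two, and none in odd characteristic. This agrees with the known dimension of the Nichols algebra, which is $36$ in characteristic two and $72$ otherwise \cite{GHV}. The new relation has central degree, which is the case that Proposition~\ref{pro:cubic} leaves aside.

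Two questions remain.

\begin{question}
Is $(\Alt_5,(12))$ the only admissible pair $(S,x)$?
\end{question}

Our arguments reduce one module modulo several different primes, so they are confined to characteristic zero.

\begin{question}
Does Theorem~\ref{thm:finite} hold over algebraically closed fields of positive characteristic?
\end{question}

\end{document}
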